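\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\PP{{\cal P}}
\def\AA{{\cal A}}
\def\KK{{\cal K}}
\def\wh{\widehat}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}
\def\inn{\operatorname{int}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}
\def\proof{\medskip\noindent{\bf Proof.} }
\def\qed{\hfill $\Box$\medskip}

\begin{document}

\title{On Markov and Bernstein inequalities\\ with a majorant in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Markov and Bernstein inequalities with a majorant estimate the derivatives of a
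polynomial whose modulus stays below a given function $\mu$. On an interval,
Nikolov and Shadrin showed that, for a large class of majorants, the exact
Markov constant comes from the snake-polynomial. In several variables there
are no snake-polynomials, and exact constants were available only for special
sets, even for $\mu\equiv1$.

We find the asymptotically exact constants, for derivatives of every order, in
the Markov inequality on every smooth domain in $\R^d$ and in the Bernstein
inequality on every regular compact set. No convexity or symmetry is assumed.
It follows that Baran's inequality is sharp, and that his conjectured formula
for the density of the equilibrium measure holds for every compact set. We
also obtain pointwise asymptotics of Christoffel functions and bulk
universality in any dimension.
\end{abstract}


\section{Introduction}

Let $K\subset\R^d$ be a compact set, let $\|\cdot\|$ be the max-norm on $K$,
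and let $\PP_n$ be the space of polynomials of total degree at most $n$. This
paper is about the size of the directional derivatives $D_y^kp$ of the
polynomials $p\in\PP_n$ that satisfy
$$
   |p(x)|\le\mu(x),\qquad x\in K,
$$
with a continuous majorant $\mu\ge0$. The question has a uniform and a
pointwise form. Real and complex coefficients give the same suprema in both,
and we allow complex ones.

\begin{problem}[Markov inequality with a majorant] \rm
Given $n,k\in\N$, determine
$$
   M_{k,\mu}(n):=\sup_{p\in\PP_n,\ |p|\le\mu}\ \max_{|y|=1}\|D_y^kp\|\,.
$$
\end{problem}

\begin{problem}[Bernstein inequality with a majorant] \rm
Given $n,k\in\N$, $x\in\inn K$ and $y\in\R^d$, determine
$$
   B_{k,\mu}(n;x,y):=\sup_{p\in\PP_n,\ |p|\le\mu}|D_y^kp(x)|\,.
$$
\end{problem}

For $K=[-1,1]$ and $\mu\equiv1$, V.\,Markov's theorem gives
$M_{k,\mu}(n)=T_n^{(k)}(1)$. Nikolov and Shadrin \cite{ns} proved that
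$M_{k,\mu}(n)=\omega_\mu^{(k)}(1)$, where $\omega_\mu$ is the snake-polynomial
oscillating between $\pm\mu$, whenever $\omega_\mu^{(k-1)}$ has a non-negative
Chebyshev expansion. On more general sets one looks for constants that are
exact as $n\to\infty$. For subsets of the line and $\mu\equiv1$, Totik
\cite{t01} found them in terms of the equilibrium measure.

In several variables, the role of the Green function is played by the
Siciak--Zakharyuta function
\begin{equation}\label{V}
   V(z)=V_K(z):=\sup\Big\{\tfrac1n\log|p(z)|:\ n\in\N,\ p\in\PP_n,\
   \|p\|\le1\Big\},\qquad z\in\C^d .
\end{equation}
The set $K$ is {\it regular} if $V$ is continuous. The following upper bound
has been known since the early 1990s.

\begin{theorem}[Baran \cite{b92}]\label{baran}
If $P\in\PP_n$ is real, $\|P\|\le1$ and $x\in\inn K$, then
$$
   |D_yP(x)|\le n\sqrt{1-P(x)^2}\ \liminf_{t\to0+}\frac{V(x+ity)}{t}\,.
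$$
\end{theorem}

This bound is sharp for $d=1$ and for centrally symmetric convex bodies.
Whether it is sharp in general was left open already for convex bodies, see
\cite{r06,blw,blmr}. The difficulty is to produce polynomials with large
derivatives. Alternation has no analogue for $d\ge2$, and neither has the
approximation of $K$ by polynomial inverse images of an interval, with control
of the Green function, on which \cite{t01} is based.

We solve both problems asymptotically. A continuous majorant $\mu\ge0$ is
called {\it admissible} if, for each $x\in K$ with $\mu(x)>0$, there is a
polynomial $R$ such that $|R|\le\mu$ on $K$ and $R(x)\ne0$. All positive
majorants are admissible, and so are the square roots of non-negative
polynomials studied in \cite{ns}. We call $K$ {\it smooth} if it is the closure
of a bounded open set with $C^3$ boundary, and we write $\nu(x)$ for the outer
unit normal. Smooth sets are regular.

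\begin{theorem}\label{M}
Let $K$ be smooth. Then the limit
$$
   \Omega(x):=\lim_{t\to0+}\frac{V(x+t^2\nu(x))}{t}
$$
exists uniformly on $\partial K$, and it is positive and continuous. For every
admissible $\mu$ and every $k\in\N$,
\begin{equation}\label{Meq}
   \lim_{n\to\infty}\frac{M_{k,\mu}(n)}{n^{2k}}
   =\frac{k!}{(2k)!}\,\max_{x\in\partial K}\ \mu(x)\,\Omega(x)^{2k}.
\end{equation}
\end{theorem}

\begin{theorem}\label{B}
Let $K$ be regular. Then the limit
$$
   \delta(x,y):=\lim_{t\to0+}\frac{V(x+ity)}{t}
$$
exists locally uniformly on $\inn K\times\R^d$. It is continuous, and it is a
norm in $y$. For every admissible $\mu$ and every $k\in\N$,
\begin{equation}\label{Beq}
   \lim_{n\to\infty}\frac{B_{k,\mu}(n;x,y)}{n^{k}}=\mu(x)\,\delta(x,y)^k,
   \qquad x\in\inn K,\quad y\in\R^d .
\end{equation}
\end{theorem}

We treat the two theorems together by means of a curve $\ga$ through $x$:
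$$
\begin{array}{lll}
\mbox{interior case:}& K\mbox{ regular},\ x\in\inn K,\ |y|=1,\quad
     &\ga(\zeta):=x+\zeta y;\\[0.5ex]
\mbox{boundary case:}& K\mbox{ smooth},\ x\in\partial K,
     &\ga(\zeta):=x-\zeta^2\nu(x).
\end{array}
$$
In \S\,\ref{sP}, both theorems are deduced from the next statement, whose
polynomials $p_n$ replace the snake-polynomials.

\begin{proposition}\label{main}
a) In both cases the limit $\sigma:=\lim_{t\to0+}V(\ga(it))/t$ exists, and
$0<\sigma<\infty$. Let $\e>0$ and $j\in\N$, with $j$ even in the boundary case.
Then there are $p_n\in\PP_n$ with $\|p_n\|\le1$ that tend to zero uniformly on
$K$ outside each neighbourhood of $x$ and satisfy
$$
   \liminf_{n\to\infty}\,n^{-j}\,|(p_n\circ\ga)^{(j)}(0)|\ge\sigma^j-\e .
$$
b) The convergence to $\sigma$ is uniform in $x\in\partial K$ in the boundary
case, and locally uniform in $(x,y)$ in the interior case.
\end{proposition}

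Definition (\ref{V}) supplies a polynomial which is exponentially large at
$\ga(it)$. Its derivatives near $x$ may well be small, because the fast
oscillation responsible for this growth may have an exponentially small
amplitude on $K$. Our idea is to localize this polynomial and then to shift it
by a small {\it complex} vector, chosen so that the fast oscillation becomes
dominant. A shift does not change the degree.


\section{Exact constants and their consequences for various sets}

1) The closest earlier results known to us are listed below. Except in
$1^\circ$, they concern $\mu\equiv1$.
{\small
$$
\begin{array}{|c|l|l|l|}
\hline
 &\mbox{set }K&\mbox{result}&\\ \hline
1^\circ&[-1,1]&M_{k,\mu}\mbox{ exactly, for a class of majorants}
       &\cite{ns}\\ \hline
2^\circ&\mbox{compact subset of }\R&B_{1,1}\mbox{ asymptotically}
       &\cite{b92,t01}\\ \hline
3^\circ&\mbox{finite union of intervals}&M_{k,1}\mbox{ asymptotically}
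       &\cite{t01,tz}\\ \hline
4^\circ&\mbox{symmetric convex body}&B_{1,1}\mbox{ asymptotically, }
       M_{k,1}\mbox{ exactly}&\cite{sa,sk,h}\\ \hline
5^\circ&\mbox{compact subset of }\R^d&\mbox{upper bound for }B_{1,1}
       &\cite{b92}\\ \hline
\end{array}
$$}
To compare Theorem \ref{B} with $5^\circ$, let $x\in\inn K$, and let
$G(x)=G_K(x)$ be the closed convex hull of the normalized gradients
\begin{equation}\label{G}
   \frac{\nabla P(x)}{\deg P\,\sqrt{1-P(x)^2}}\,,\qquad
   P\mbox{ real and non-constant},\quad\|P\|\le1,\quad|P(x)|<1 .
\end{equation}

\begin{corollary}\label{sharp}
If $K$ is regular, then $\delta(x,\cdot)$ is the support function of $G(x)$.
In other words, the factor in Theorem \ref{baran} is best possible at every
interior point and in every direction.
\end{corollary}

\proof
The support function is at most $\delta(x,y)$ by Theorem \ref{baran}. It is at
least $B_{1,1}(n;x,y)/n$ for each $n$, and this tends to $\delta(x,y)$.
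\qed

2) For a convex body, both constants have a geometric meaning. Let $b^*(x,y)$
be the largest $b$ such that $K$ contains an ellipse
$\phi\mapsto x-a+a\cos\phi+by\sin\phi$ with some $a\in\R^d$. Burns, Levenberg,
Ma'u and R\'ev\'esz \cite{blmr} proved that $\delta=1/b^*$. So, by
Corollary \ref{sharp}, the inscribed ellipse method of Sarantopoulos \cite{sa}
gives the exact Bernstein factor of every convex body. This confirms the
hypothesis put forward in \cite{r06}.

Let $K$ be convex and smooth, and let $\ell(x)$ be its width in the direction
$\nu(x)$. Then $K$ lies in a slab of width $\ell(x)$. It also contains the chord
that starts at a contact point of the opposite face of this slab and points to
$x+t^2\nu(x)$. Chebyshev's inequality for the slab and for the chord gives
$\cosh V(x+t^2\nu(x))=1+2t^2/\ell(x)+o(t^2)$. Hence $\Omega^2=4/\ell$, and
(\ref{Meq}) becomes
$$
   \lim_{n\to\infty}\frac{M_{k,\mu}(n)}{T_n^{(k)}(1)}
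   =\max_{x\in\partial K}\ \mu(x)\Big(\frac{2}{\ell(x)}\Big)^k .
$$

3) Let $\lambda_K:=(dd^cV_K^*)^d$ be the equilibrium measure of $K$, where the
star denotes upper regularization and $d^c=i(\bar\partial-\partial)$. Baran
\cite{b95} proved that its density in $\inn K$ is at least $d!\vol G(x)$, and
he conjectured that equality holds. For symmetric convex bodies this follows
from a formula of Bedford and Taylor \cite{bt86}. For general convex bodies,
the density was expressed through $\delta$ in \cite{blmr}. We prove the
conjecture without any assumption on the set.

\begin{theorem}\label{E}
For every compact $K\subset\R^d$ with non-empty interior,
$$
   d\lambda_K(x)=d!\,\vol G_K(x)\,dx\qquad\mbox{on }\inn K .
$$
If $K$ is regular, then this density is continuous.
\end{theorem}

4) The same body $G(x)$ governs the corresponding problem in $L_2$. Let $\rho$
be a finite positive measure on $K$ with the Bernstein--Markov property, that
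is, $\|p\|\le e^{o(n)}\|p\|_{L_2(\rho)}$ uniformly in $p\in\PP_n$. Let $\KK_n$
be the reproducing kernel of $\PP_n$ in $L_2(\rho)$.

\begin{theorem}\label{U}
Let $K$ be regular and $x\in\inn K$. Suppose that, in a neighbourhood of $x$,
the measure $\rho$ has a density $W$ which is positive and continuous at $x$.
Then
$$
   \lim_{n\to\infty}\frac1{n^d}\,\KK_n\Big(x+\frac an,\,x+\frac bn\Big)
   =\frac{1}{(2\pi)^d\,W(x)}\int_{G(x)}e^{i(a-b)\cdot\theta}\,d\theta,
   \qquad a,b\in\R^d .
$$
\end{theorem}

For $a=b=0$, this is the pointwise asymptotics of the Christoffel function,
whose weak-$*$ form is due to Berman, Boucksom and Witt Nystr\"om \cite{bbw}.
For $d=1$, it is the bulk universality of Lubinsky, Simon and Totik
\cite{l,si,t09}. For $d\ge2$, Kro\'o and Lubinsky \cite{kl} obtained such limits
for sets like the ball and the simplex, where an explicit model measure is
available.


\section{Proof of Theorems \ref{M} and \ref{B}}\label{sP}

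We use the following standard facts, see \cite{k}. The function $V$ is the
upper envelope of the plurisubharmonic (psh) functions $U$ on $\C^d$ such that
$U\le0$ on $K$ and $U\le\log^+|z|+O(1)$. For regular $K$, it is itself one of
these functions. It decreases when $K$ grows, $V(\bar z)=V(z)$, and
\begin{equation}\label{BW}
   |p(z)|\le\|p\|\,e^{nV(z)},\qquad p\in\PP_n .
\end{equation}
For the real unit ball, Lundin's formula reads $\cosh2V(z)=|z|^2+|z\cdot z-1|$,
where the dot product is bilinear. Hence, for a real ball $B$ with centre $x$
and radius $r$,
\begin{equation}\label{ball}
   V_B(z)\le C\,\frac{|\im z|}{r}\quad\mbox{if }|z-x|\le\frac r2,\qquad\quad
   V_B(z)\le C\Big(\frac{\dist(z,B)}{r}\Big)^{1/2}\quad\mbox{for all }z .
\end{equation}
Consequently, a compact union of real balls of a fixed radius, in particular a
smooth set, is regular and satisfies
\begin{equation}\label{hol}
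   V(z)\le C\dist(z,K)^{1/2}.
\end{equation}
Thus, in the interior and in the boundary case alike,
\begin{equation}\label{lip}
   V(\ga(\zeta))\le C|\zeta|\qquad\mbox{for small }\zeta\in\C .
\end{equation}
We also need Bernstein's inequality for entire functions, see
\cite[Ch.\,6 and 11]{bo}.

\begin{lemma}\label{bern}
Let $f$ be an entire function of exponential type. If $|f|\le A$ on $\R$ and
$|f(it)|\le Ce^{\sigma|t|}$ for $t\in\R$, then $|f^{(j)}|\le A\sigma^j$ on $\R$.
\end{lemma}

Existence, positivity and continuity of $\Omega$ and $\delta$ follow from
Proposition \ref{main}; by homogeneity it is enough to consider $|y|=1$. Once
(\ref{Beq}) is proved, $\delta(x,\cdot)$ is a limit of seminorms, hence a norm.

\medskip
1) {\it The lower bounds.} Let $\mu(x)>0$, and take a polynomial $R$ with
$|R|\le\mu$ and $R(x)\ne0$. With the polynomials of Proposition \ref{main}, set
$$
   \tilde p_n:=(1-\e)\,\mu(x)\,\frac{R}{R(x)}\ p_{n-\deg R}\in\PP_n .
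$$
By continuity, $|\tilde p_n|\le\mu$ in a fixed neighbourhood of $x$ in $K$. On
the rest of $K$ we have $|\tilde p_n|\le|R|\le\mu$ for large $n$. By (\ref{BW}),
(\ref{lip}) and Cauchy's estimates, $(p_n\circ\ga)^{(i)}(0)=O(n^i)$ for every
$i$. So the Leibniz formula gives
$$
   \liminf n^{-j}|(\tilde p_n\circ\ga)^{(j)}(0)|\ge(1-\e)\mu(x)(\sigma^j-\e).
$$
In the interior case take $j=k$. In the boundary case take $j=2k$, and note that
$|(p\circ\ga)^{(2k)}(0)|=\frac{(2k)!}{k!}|D_{\nu(x)}^kp(x)|$. Letting $\e\to0$,
we get the lower bounds in (\ref{Beq}) and (\ref{Meq}).

\medskip
2) {\it The upper bound in {\rm(\ref{Beq})}.} Let $p_n\in\PP_n$ and
$|p_n|\le\mu$. By (\ref{BW}) and (\ref{lip}), the functions
$\zeta\mapsto p_n(x+\zeta y/n)$ form a normal family. Each limit function $f$ is
of exponential type, and
$$
   |f|\le\mu(x)\ \mbox{ on }\R,\qquad|f(it)|\le\|\mu\|\,e^{\delta(x,y)|t|}.
$$
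Lemma \ref{bern} gives $|f^{(k)}(0)|\le\mu(x)\delta(x,y)^k$, as required.

\medskip
3) {\it The upper bound in {\rm(\ref{Meq})}.} Let
$M_{k,\mu}(n)=|D_{y_n}^kp_n(z_n)|$, where $|p_n|\le\mu$, $z_n\in K$ and
$|y_n|=1$. Write $z_n=x_n-s_nn^{-2}\nu(x_n)$, where $x_n$ is a boundary point
nearest to $z_n$, and put
$$
   g_n(w):=p_n(z_n+w/n^2),\qquad w\in\C^d .
$$
By (\ref{BW}) and (\ref{hol}), $|g_n(w)|\le\|\mu\|\exp(C|w|^{1/2})$. Pass to a
subsequence which realizes $\limsup n^{-2k}M_{k,\mu}(n)$ and along which
$g_n\to g$ locally uniformly, $x_n\to x$, $y_n\to y$ and $s_n\to s\in[0,\infty]$.
We have to estimate $|D_y^kg(0)|$.

The function $g$ has exponential type zero, so it is constant on each real line
on which it is bounded. If $s=\infty$, then $g$ is bounded on $\R^d$, and
$D_y^kg(0)=0$. Let $s<\infty$ and $\nu=\nu(x)$. Then $|g|\le\mu(x)$ on the real
half-space $w\cdot\nu<s$. Therefore the derivatives of $g$ in directions
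orthogonal to $\nu$ vanish, and $g(w)=H(s-w\cdot\nu)$ with an entire $H$. The
function
$$
   f(\zeta):=H(\zeta^2)=\lim p_n\big(x_n-(\zeta/n)^2\,\nu(x_n)\big)
$$
is of exponential type, and $|f|\le\mu(x)$ on $\R$. By (\ref{BW}) and
Proposition \ref{main}.b, $|f(it)|\le\|\mu\|e^{\Omega(x)|t|}$. Hence
$|f^{(2k)}|\le\mu(x)\Omega(x)^{2k}$ on $\R$. Finally, as one checks on monomials,
$$
   H^{(k)}(s)=\frac{1}{2^{2k-1}(k-1)!}\int_0^1(1-t^2)^{k-1}f^{(2k)}(t\sqrt s)\,dt,
$$
and the weight on the right has total mass $k!/(2k)!$. Thus
$|D_y^kg(0)|\le|H^{(k)}(s)|\le\frac{k!}{(2k)!}\mu(x)\Omega(x)^{2k}$.
\qed


\section{Preliminaries}\label{pre}

1) We introduce coordinates $z=\pi(w)$ in which $x$ looks like an interior
point. In the interior case, set $\pi(w):=x+w$ and $\mathbf e:=y$.

In the boundary case, write $z=x+u-s\nu$, where $\nu=\nu(x)$ and $u\cdot\nu=0$.
Near $x$, the set $K$ is given by
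\begin{equation}\label{graph}
   s\ge\varphi(u),\qquad\varphi(u)=h(u)+O(|u|^3),
\end{equation}
with a quadratic form $h$. We identify $\C^{d-1}$ with the complexified tangent
space and set
$$
   \pi(w):=x+u-(h(u)+v^2)\,\nu,\qquad w=(u,v)\in\C^{d-1}\times\C,\qquad
   \mathbf e:=(0,1).
$$
In one variable, a quadratic substitution was used to pass from Bernstein to
Markov inequalities in \cite{knt}.

In both cases $\ga(\zeta)=\pi(\zeta\mathbf e)$, and $\wh K:=\pi^{-1}(K)$ is a
compact subset of $\C^d$ with $\pi(\wh K)=K$. We write $\wh F:=F\circ\pi$ for
any function $F$, and $B_r:=\{w\in\R^d:|w|\le r\}$.

\begin{lemma}\label{chart}
There are a real quadratic polynomial $\xi$ and constants $c,C>0$ such that
\begin{itemize}
\item[a)] $\xi(z)\ge c|z-x|^2$ on $K$, and $c|w|^2\le\wh\xi(w)\le1$ on
$\wh K\cup B_1$;
\item[b)] $|\xi(\ga(\zeta))|\le C|\zeta|^2$ and $\xi(\ga(it))\le-ct^2$ for small
$\zeta\in\C$ and $t\in\R$;
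\item[c)] $\wh V(w)\le C|w|^{3/2}$ on $B_1$;
\item[d)] $|\im w|\le C|w|^{3/2}$ on $\wh K$.
\end{itemize}
The constants are uniform for $x$ in $\partial K$, or in a compact subset of
$\inn K$.
\end{lemma}

\proof
In the interior case take $\xi(z)=c_1(z-x)\cdot(z-x)$ with a small $c_1>0$.
Here $\wh K$ is real and $\wh V=0$ on a real neighbourhood of $0$, so all the
claims are clear.

In the boundary case, there is $C_0$ such that $|h(u)|\le C_0|u|^2$, and
$s\ge-C_0|z-x|^2$ on $K\cup\pi(B_1)$. Take
$$
   \xi(z):=c_1\big(s+(2C_0+1)(z-x)\cdot(z-x)\big).
$$
On $K\cup\pi(B_1)$ we have $\xi\ge c_1(|s|+|z-x|^2)$, while
$|w|^2=|u|^2+|s-h(u)|$. This gives (a) for small $c_1$, and (b) is immediate.

By compactness, it suffices to check (c) and (d) for small $w$. For real $w$,
(\ref{graph}) gives $\dist(\pi(w),K)\le C|u|^3$, and (c) follows from
(\ref{hol}). For $w\in\wh K$, the vector $u$ is real, and $v^2=s-h(u)$ is a real
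number not less than $-C|u|^3$. This gives (d).
\qed

2) Let $\AA_n$ be the linear span of the products of at most $n$ factors, each
of which is a coordinate of $w$ or of $\pi(w)$. Then $\wh p\in\AA_n$ for
$p\in\PP_n$, and
$$
   \AA_n\subset\PP_{2n},\qquad\AA_n\AA_m\subset\AA_{n+m}.
$$
Since $\deg\pi\le2$, the difference $\pi(w+a)-\pi(w)$ is affine in $w$. Hence
{\it $\AA_n$ is invariant under all complex shifts}. In the interior case,
$\AA_n=\PP_n$.

\begin{lemma}\label{alg}
Let $g\in\AA_n$. In the boundary case, the even part of $g$ with respect to $v$
equals $\wh p$ for some $p\in\PP_n$. In both cases,
$$
   |g(w)|\le3\,e^{n\wh V(w)}\max_{\wh K}|g|,\qquad w\in\C^d .
$$
\end{lemma}

\proof
Only the boundary case needs a proof. The space $\AA_n$ is spanned by the
monomials $u^\alpha s^iv^l$ with $|\alpha|+i+l\le n$, and $v^2=s-h(u)$ is a
polynomial of degree at most two in $z$. This proves the first claim. Let
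$g^*(u,v):=g(u,-v)$. Then $g+g^*=\wh p_1$ and $gg^*=\wh p_2$, with
$p_1\in\PP_n$ and $p_2\in\PP_{2n}$. So $g^2-\wh p_1g+\wh p_2=0$, whence
$|g|\le|\wh p_1|+|\wh p_2|^{1/2}$. As $\wh K$ is symmetric in $v$, it remains
to apply (\ref{BW}).
\qed

3) Polynomials like those in the next lemma are the fast decreasing polynomials
of Ivanov and Totik \cite{it}. We give a construction, since we need several of
their properties at once. The exponent $5/8$ is chosen so that
$\wh\xi^{\,5/8}\ge c|w|^{5/4}$ dominates the terms $|w|^{3/2}$ of
Lemma \ref{chart}.

\begin{lemma}\label{cut}
For all sufficiently large $m$, there are a number $c_m\in[1,2]$, with
$c_m\to1$, and a univariate polynomial $S_m$ of degree at most $40m$, such that
\begin{itemize}
\item[a)] $S_m(0)=1$, and $S_m\ge1$ on $(-\infty,0]$;
\item[b)] $0\le S_m(s)\le\min\{1,\,c_m\exp(-ms^{5/8})\}$ on $[0,1]$;
\item[c)] for each $\e>0$ there is $\tau>0$, independent of $m$, such that
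$$
   |S_m(\zeta)|\le2\exp\big(m(\e-s^{5/8})\big),\qquad
   s\in[0,1],\quad\zeta\in\C,\quad|\zeta-s|\le\tau .
$$
\end{itemize}
\end{lemma}

\proof
Define $F_N$ by $F_N(\sin^2\phi)=\sin^2N\phi/(N\sin\phi)^2$. It is a polynomial
of degree $N-1$ with $F_N(0)=1$ and all zeros in $(0,1]$. On $[0,1]$ it
satisfies $0\le F_N(s)\le\min\{1,1/(N^2s)\}$. Set
$$
   S_m:=\prod_{N=2,4,8,\ldots;\ N\le m}F_N^{\lceil6mN^{-5/4}\rceil},
   \qquad c_m:=\exp(6m^{-1/4}).
$$
The degree is at most $\sum(6mN^{-1/4}+N)\le40m$, and (a) is clear.

If $s<16/m^2$, then $ms^{5/8}\le6m^{-1/4}$, and (b) follows from $S_m\le1$.
Otherwise some $N$ in the product satisfies $4\le N^2s<16$. For this $N$ we have
$F_N(s)\le1/4$ and $6mN^{-5/4}\ge ms^{5/8}$, which gives (b).

For (c), take an interval $I\subset[0,1]$ containing $s$, of a length depending
only on $\e$, on which $t^{5/8}\ge s^{5/8}-\e/2$. Then apply (b), (\ref{BW}) and
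the second estimate in (\ref{ball}) on $I$.
\qed


\section{Proof of Proposition \ref{main}.a}

In this section we put
$$
   \sigma:=\limsup_{t\to0+}\frac{\wh V(it\mathbf e)}{t}\,.
$$
By (\ref{lip}), $\sigma<\infty$. The polynomials $T_l(1-2\xi)$ in (\ref{V}) and
Lemma \ref{chart}.b give $V(\ga(it))\ge ct$ for small $t>0$, so $\sigma>0$.
Below, $\eta>0$ is small, and the constants $C$ do not depend on it. The next
lemma is the heart of the proof.

\begin{lemma}\label{peak}
For every small $\eta>0$, there are $N\in\N$ and $q\in\AA_N$ such that
$$
   q(0)=1,\qquad
   \frac{d}{dt}\log|q(it\mathbf e)|\Big|_{t=0}\ge(\sigma-C\eta)N,\qquad
   |q|\le\exp\big(\eta N\wh\xi^{\,5/8}\big)\ \mbox{ on }\wh K .
$$
\end{lemma}

\proof
The parameters $r$, $r'$, $t_0$, $n$ are chosen in this order.

\smallskip
1) {\it Two radii.} By Lemma \ref{chart}.a,c, there is $r\in(0,\frac12)$ such that
\begin{equation}\label{r}
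   \wh V\le\eta\,\wh\xi^{\,5/8}\qquad\mbox{on }E:=\wh K\cup B_{2r}.
\end{equation}
Suppose that $q\in\AA_N\subset\PP_{2N}$ and $|q|\le1$ on $B_r$. By (\ref{ball})
and Lemma \ref{chart}.d, we have $\log|q(w)|\le CN|w|^{3/2}/r$ for $w\in\wh K$
with $|w|\le r/2$. So there is $r'>0$, independent of $N$ and $q$, such that
\begin{equation}\label{r'}
   q\in\AA_N,\ \ |q|\le1\mbox{ on }B_r\quad\Rightarrow\quad
   |q|\le\exp\big(\eta N\wh\xi^{\,5/8}\big)\ \mbox{ on }\wh K\cap\{|w|\le r'\}.
\end{equation}

2) {\it Localization.} Take a small $t_0>0$ with
$\wh V(it_0\mathbf e)>(\sigma-\eta)t_0$; how small is specified in step 4. By
(\ref{V}), and by taking powers, there are arbitrarily large $n$ and
$p\in\PP_n$ with
$$
   \|p\|\le1,\qquad|\wh p(it_0\mathbf e)|\ge e^{n(\sigma-\eta)t_0}.
$$
Take $n$ so large that $n\eta t_0>\log2$, and that $m:=\lceil2\eta n\rceil$ is
at most $3\eta n$ and is allowed in Lemma \ref{cut}. Set
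$$
   f:=\wh p\cdot S_m(\wh\xi\,)\in\AA_N,\qquad N:=n+80m\le(1+240\eta)n .
$$
From (\ref{BW}), (\ref{r}) and Lemmas \ref{chart} and \ref{cut} we get
\begin{equation}\label{f1}
   |f|\le2\ \mbox{ on }E,\qquad|f(it_0\mathbf e)|\ge e^{n(\sigma-\eta)t_0}.
\end{equation}
Moreover, $\wh V$ and $\wh\xi$ are uniformly continuous near $E$. So, by
(\ref{BW}), (\ref{r}) and Lemma \ref{cut}.c, for each $\e>0$ there is
$\tau(\e)>0$, {\it independent of $t_0$, $n$ and $p$}, such that
\begin{equation}\label{f2}
   |f(w+a)|\le2\exp\Big(n\big(\e-\eta\,\wh\xi(w)^{5/8}\big)\Big),\qquad
   w\in E,\quad a\in\C^d,\quad|a|\le\tau(\e).
\end{equation}

3) {\it Choice of the shift.} Let $(w_*,t_*)$ be a point of maximum of
$$
   L(w,t):=\log|f(w+it\mathbf e)|-n(\sigma-2\eta)t,\qquad
   w\in B_{2r},\quad0\le t\le t_0,
$$
and let $a:=w_*+it_*\mathbf e$. By (\ref{f1}),
$L(0,t_0)\ge n\eta t_0>\log2\ge L(w,0)$ for all $w\in B_{2r}$. Hence $t_*>0$,
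and, since we may assume $2\eta<\sigma$,
\begin{equation}\label{f3}
   |f(a)|>2,\qquad
   \frac{d}{dt}\log|f(a+it\mathbf e)|\Big|_{t=0}\ge n(\sigma-2\eta).
\end{equation}
The second inequality holds because $L(w_*,t)\le L(w_*,t_*)$ for $0\le t<t_*$.

If $t_0\le\tau(\e)$, we may apply (\ref{f2}) to the point $w_*$ and the shift
$it_*\mathbf e$. Together with $|f(a)|>2$, this gives
$\eta\,\wh\xi(w_*)^{5/8}<\e$. Therefore $a\to0$ as $t_0\to0$, uniformly in $n$
and $p$.

\smallskip
4) {\it Conclusion.} Let $\e':=\eta\,(c\,r'^2)^{5/8}$, with $c$ from
Lemma \ref{chart}.a. Fix $t_0$ so small that $|a|\le\min\{r,\tau(\e')\}$, and set
$$
   q(w):=\frac{f(w+a)}{f(a)}\,.
$$
By shift invariance, $q\in\AA_N$. Clearly $q(0)=1$, and (\ref{f3}) gives the
required bound for the derivative.

If $w\in B_r$, then $w+w_*\in B_{2r}$, and the inequality
$L(w+w_*,t_*)\le L(w_*,t_*)$ means that $|q(w)|\le1$. So (\ref{r'}) gives the
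last claim of the lemma for $|w|\le r'$. For $w\in\wh K$ with $|w|>r'$,
inequalities (\ref{f2}) and (\ref{f3}) give $|f(w+a)|\le2<|f(a)|$, that is,
$|q(w)|<1$.
\qed

\noindent{\bf Proof of Proposition \ref{main}.a.}
Fix $\eta$, and take $q$ and $N$ from Lemma \ref{peak}. For any large $n$, set
$$
   l:=\Big\lfloor\frac{n}{(1+240\eta)N}\Big\rfloor,\qquad
   m:=\lceil2\eta Nl\rceil\le3\eta Nl,\qquad
   g_n:=c_m^{-1}\,q^l\,S_m(\wh\xi\,).
$$
Then $g_n\in\AA_n$, and
\begin{equation}\label{g}
   |g_n|\le\exp\big(-\eta Nl\,\wh\xi^{\,5/8}\big)\qquad\mbox{on }\wh K .
\end{equation}

1) For small $t>0$ we have $S_m(\wh\xi(it\mathbf e))\ge1$. So, by
Lemma \ref{alg},
$$
   |q(it\mathbf e)|^l\le2|g_n(it\mathbf e)|\le6\,e^{n\wh V(it\mathbf e)}.
$$
Letting $n\to\infty$ and then $t\to0$, we obtain
$$
   \liminf_{t\to0+}\frac{\wh V(it\mathbf e)}{t}\ge\frac{\sigma-C\eta}{1+240\eta}\,.
$$
As $\eta$ is arbitrary, the upper limit $\sigma$ is a limit.

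\smallskip
2) By Lemma \ref{chart}.b, and by (\ref{BW}) and (\ref{ball}) for the interval
$[0,1]$, the function $S_m(\xi(\ga(\zeta)))$ is bounded by $C$ in the disc
$|\zeta|\le1/m$. Hence its $i$-th derivative at $0$ does not exceed
$C\,i!\,(3\eta Nl)^i$ in modulus, while its value at $0$ is $1$. Next, $q$ is
fixed and $q(0)=1$, so
$$
   D_{\mathbf e}^i(q^l)(0)=\big(lD_{\mathbf e}q(0)\big)^i+O(l^{i-1}),\qquad
   \beta:=|D_{\mathbf e}q(0)|/N\ge\sigma-C\eta\ge\sigma/2 .
$$
By the Leibniz formula, for large $n$,
$$
   |D_{\mathbf e}^jg_n(0)|\ge(1-C_j\eta)(\beta Nl)^j\ge(1-C_j'\eta)(\sigma n)^j,
$$
with constants independent of $\eta$.

In the interior case, define $p_n\in\PP_n$ by $\wh p_n=g_n$. In the boundary
case, let $\wh p_n$ be the even part of $g_n$, as in Lemma \ref{alg}; this does
not change $D_{\mathbf e}^jg_n(0)$, since $j$ is even. In both cases
$(p_n\circ\ga)^{(j)}(0)=D_{\mathbf e}^jg_n(0)$. By (\ref{g}),
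$|p_n|\le\exp(-\eta Nl\,\xi^{5/8})$ on $K$. So, for small $\eta$, the
polynomials $p_n$ have all the required properties.
\qed


\section{Proof of Proposition \ref{main}.b}

Let $X$ be either $\partial K$ or a compact set of pairs $(x,y)$ with
$x\in\inn K$ and $|y|=1$. Write $\ga_\alpha$ for the curve that corresponds to
$\alpha\in X$. Fix $t_1>0$ so that, for all $\alpha\in X$ and $0<t\le t_1$,
Lemma \ref{chart}.b applies and $V(\ga_\alpha(it))<1$.

The functions $\alpha\mapsto V(\ga_\alpha(it))/t$ are uniformly bounded, and
they converge pointwise as $t\to0$. So it is enough to show that they are
equicontinuous. We use the familiar device of composing $V$ with a map close to
the identity.

\begin{lemma}
For each $\eta>0$ there is $\kappa>0$ such that
$$
   V(\ga_{\alpha'}(it))\le(1+82\eta)\,V(\ga_\alpha(it)),\qquad
   \alpha,\alpha'\in X,\quad|\alpha-\alpha'|<\kappa,\quad0<t\le t_1 .
$$
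\end{lemma}

\proof
We mark the objects related to $\alpha'$ with a prime. Let $O$ be a rotation
close to the identity which takes $y$ to $y'$, or $\nu$ to $\nu'$. In the
interior and in the boundary case, respectively, set
$$
   \Phi(z):=x'+O(z-x),\qquad
   \Phi(x+u-s\nu):=x'+Ou-\big(s+h'(Ou)-h(u)\big)\nu' .
$$
Then $\Phi$ is a polynomial map with $\Phi\circ\ga_\alpha=\ga_{\alpha'}$. As
$\kappa\to0$, it tends to the identity on compact subsets of $\C^d$, uniformly
in $\alpha,\alpha'$.

Let $z\in K$ lie within a fixed small distance of $x$. In the interior case,
$\Phi(z)\in K$. In the boundary case, (\ref{graph}) gives
$\dist(\Phi(z),K)\le C|z-x|^3$. So in both cases $V(\Phi(z))\le C|z-x|^{3/2}$.
Also, $V\circ\Phi\to V$ uniformly on compact sets. Therefore, for small $\kappa$,
$$
   V\circ\Phi\le\eta\,\xi^{5/8}\ \mbox{ on }K,\qquad
   V\circ\Phi\le1+\eta\ \mbox{ on }\{V\le1\}.
$$
Consider the psh function
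$$
   U:=V\circ\Phi+\frac\eta m\log\big|\tfrac12S_m(\xi)\big| .
$$
By Lemma \ref{cut}.b, $U\le0$ on $K$. The polynomial $S_m(\xi)$ has degree at
most $80m$ and norm $1$, so $U<A:=1+82\eta$ on $\{V\le1\}$. Hence the function
equal to $\max\{U/A,V\}$ on $\{V<1\}$ and to $V$ elsewhere is psh, and it belongs
to the family whose envelope is $V$. Thus $U\le AV$ on $\{V<1\}$. We apply this
at the point $\ga_\alpha(it)$, where $S_m(\xi)\ge1$, and let $m\to\infty$.
\qed


\section{Proof of Theorem \ref{E}}

We use the theorem of Bedford and Taylor \cite{bt82}, see also \cite{k}, that
$(dd^c\,\cdot)^d$ is weakly continuous on locally bounded psh functions, both
under locally uniform convergence and under increasing convergence almost
everywhere. Recall also that $\lambda_K$ is supported on $K$.

\medskip
1) Let $K$ be regular and $x\in\inn K$. By Theorem \ref{B},
\begin{equation}\label{blow}
   V_t(z):=\frac{V(x+tz)}{t}\ \to\ \delta(x,\im z),\qquad t\to0+,
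\end{equation}
locally uniformly in $\C^d$. For a smooth convex function $\psi$ on $\R^d$ and
$z=a+ib$, we have $(dd^c\psi(b))^d=d!\det D^2\psi(b)\,da\,db$. By approximation,
for any convex $\psi$ this measure is the product of $d!\,da$ and the real
Monge--Amp\`ere measure of $\psi$. By Corollary \ref{sharp}, $\delta(x,\cdot)$
is the support function of $G(x)$, so its real Monge--Amp\`ere measure is the
mass $\vol G(x)$ placed at the origin.

On the other hand, $(dd^cV_t)^d$ is the image of $t^{-d}\lambda_K$ under the map
$z\mapsto(z-x)/t$. So (\ref{blow}) implies
$$
   \lim_{t\to0+}\frac{\lambda_K(x+B_t)}{\vol B_t}=d!\,\vol G(x)
   \qquad\mbox{for every }x\in\inn K .
$$
A measure whose symmetric derivative is finite at every point of an open set is
absolutely continuous there, and that derivative is its density. The density is
continuous because $\delta$ is.

\medskip
2) For an arbitrary $K$, the sets $K_j:=K+B_{1/j}$ are regular by (\ref{hol}).
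The functions $V_{K_j}$ increase to $V_K$, which equals $V_K^*$ almost
everywhere. Hence $\lambda_{K_j}\to\lambda_K$ weakly.

For $x\in\inn K$, the convex sets $G_{K_j}(x)$ increase and lie in $G_K(x)$.
Their union is dense in $G_K(x)$, because $\|P\|\le1$ implies $(1-\e)|P|\le1$ on
$K_j$ for large $j$. Thus $\vol G_{K_j}(x)$ increases to $\vol G_K(x)$, and the
theorem follows from step 1 by monotone convergence.
\qed


\section{Proof of Theorem \ref{U}}

We may assume that $W(x)=1$. Write $G:=G(x)$, and for $p\in\PP_n$ set
$$
   p^\sharp(z):=p(x+z/n),\qquad\|p\|_n^2:=n^d\int|p|^2\,d\rho .
$$
Let $PW$ be the space of functions in $L_2(\R^d)$ whose Fourier transform is
supported in the symmetric convex body $G$.

\begin{lemma}\label{u1}
If $p_n\in\PP_n$ and $\|p_n\|_n=O(1)$, then $(p_n^\sharp)$ is locally bounded in
$\C^d$. If a subsequence converges to $f$, then $f\in PW$, and
$\|f\|_{L_2}\le\liminf\|p_n\|_n$ along that subsequence.
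\end{lemma}

\proof
Take a small cube centred at $x$ on which $W\ge\frac12$. The tensor products of
orthonormal Legendre polynomials of this cube are uniformly bounded on the
concentric cube of half the size. So $|p_n|\le C\|p_n\|_n$ on the smaller cube.
On the whole of $K$ we have $|p_n|\le e^{o(n)}$.

Hence, with $\xi$ from Lemma \ref{chart} and a suitable $m=o(n)$, the
polynomials $(1-\xi)^mp_n\in\PP_{n+2m}$ are uniformly bounded on $K$. Since
$(1-\xi(x+z/n))^m\to1$ locally uniformly, (\ref{BW}) and (\ref{blow}) give local
boundedness and the estimate $|f(z)|\le Ce^{\delta(x,\im z)}$. By the
Paley--Wiener--Schwartz theorem and Corollary \ref{sharp}, the spectrum of $f$
lies in $G$. The bound for the norm follows from Fatou's lemma.
\qed

\begin{lemma}\label{u2}
For each $f$ in a dense subset of $PW$, there are $p_n\in\PP_n$ such that
$p_n^\sharp\to f$ pointwise on $\R^d$ and $\|p_n\|_n\to\|f\|_{L_2}$.
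\end{lemma}

\proof
We take those $f$ whose Fourier transform is smooth and supported in
$(1-\eta)G$ for some $\eta\in(0,1)$.

\smallskip
1) Let $\theta$ be the vector (\ref{G}) of a polynomial $P$, and write
$P=\cos\phi$ on $K$, with $\phi\in[0,\pi]$. The function
$$
   e^{il\phi(x)}\Big(\cos l\phi-i\,\frac{\sin l\phi\,\sin\phi}{\sin\phi(x)}\Big),
   \qquad l=\lfloor cn/\deg P\rfloor,\quad c>0,
$$
is a polynomial of degree at most $cn+O(1)$. It is bounded on $K$ uniformly in
$n$, and its value at $x+z/n$ tends to $e^{ic\theta\cdot z}$ for real $z$.

Let $\Theta$ be the convex hull of the vectors (\ref{G}), so that $\Theta$ is
dense in $G$. Taking products, we obtain for each $\theta\in(1-\eta)\Theta$
uniformly bounded polynomials $E_{\theta,n}$ of degree at most $(1-\eta)n+O(1)$
with $E_{\theta,n}(x+z/n)\to e^{i\theta\cdot z}$.

\smallskip
2) Choose $A$ with $K\subset x+[-\frac A2,\frac A2]^d$, and let
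$\e:=\eta/(2dA)$. Let $g$ be a Schwartz function with spectrum in $[-\e,\e]^d$.
Sum $g(nA\,\cdot)$ over the images of $\phi\in\R^d$ under the group generated by
the reflections $\phi_i\mapsto\pm\pi-\phi_i$. By Poisson's formula, the sum is a
trigonometric polynomial of degree at most $nA\e$ in each $\phi_i$. It is
invariant under the reflections, so it is an algebraic polynomial $Q_{g,n}$ in
the variables $x_i+A\sin\phi_i$, of total degree at most $\eta n/2$.

On $K$ we may take $|\phi_i|\le\pi/6$, and then $Q_{g,n}=g(nA\phi)+O(n^{-J})$
for every $J$. Hence $Q_{g,n}(x+z/n)\to g(z)$, and
$$
   |Q_{g,n}(x+z/n)|\le C_J(1+|z|)^{-J},\qquad x+z/n\in K .
$$

3) By a partition of unity on the Fourier side, $f$ is a finite sum
$\sum_je^{i\theta_j\cdot z}g_j(z)$, with $\theta_j\in(1-\eta)\Theta$ and $g_j$ as
in step 2. Then $p_n:=\sum_jE_{\theta_j,n}Q_{g_j,n}$ belongs to $\PP_n$ for large
$n$, and $p_n^\sharp\to f$. The contribution to $\|p_n\|_n^2$ of a small
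neighbourhood of $x$ tends to $\|f\|_{L_2}^2$ by dominated convergence. The rest
of $K$ contributes $O(n^{d-2J})$.
\qed

\noindent{\bf Proof of Theorem \ref{U}.}
Fix $b\in\R^d$. The reproducing kernels
$$
   k_n:=n^{-d}\KK_n(\cdot,x+b/n),\qquad
   k_\infty(z):=(2\pi)^{-d}\int_Ge^{i(z-b)\cdot\theta}d\theta
$$
are the unique minimizers, on $\PP_n$ and on $PW$, of the functionals
$$
   I_n(p):=\|p\|_n^2-2\operatorname{Re}p^\sharp(b),\qquad
   I(f):=\|f\|_{L_2}^2-2\operatorname{Re}f(b).
$$
Since $\|k_n\|_n^2=k_n^\sharp(b)$, Lemma \ref{u1} applied to $k_n/\|k_n\|_n$
shows that $\|k_n\|_n=O(1)$. Let $f$ be the limit of a subsequence of
$(k_n^\sharp)$. By Lemma \ref{u1}, $f\in PW$ and $I(f)\le\limsup I_n(k_n)$. By
Lemma \ref{u2}, $\limsup I_n(k_n)\le\min I$. Hence $f=k_\infty$, and so the whole
sequence $k_n^\sharp$ converges to $k_\infty$.
\qed


\begin{thebibliography}{99}
\small

\bibitem{b92} M.\,Baran, Bernstein type theorems for compact sets in $\R^n$,
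{\it J. Approx. Theory} {\bf 69} (1992), 156--166; revisited, {\it ibid.}
{\bf 79} (1994), 190--198.

\bibitem{b95} M.\,Baran, Complex equilibrium measure and Bernstein type theorems
for compact sets in $\R^n$, {\it Proc. Amer. Math. Soc.} {\bf 123} (1995),
485--494.

\bibitem{bt82} E.\,Bedford, B.\,A.\,Taylor, A new capacity for plurisubharmonic
functions, {\it Acta Math.} {\bf 149} (1982), 1--40.

\bibitem{bt86} E.\,Bedford, B.\,A.\,Taylor, The complex equilibrium measure of a
symmetric convex set in $\R^n$, {\it Trans. Amer. Math. Soc.} {\bf 294} (1986),
705--717.

\bibitem{bbw} R.\,Berman, S.\,Boucksom, D.\,Witt Nystr\"om, Fekete points and
convergence towards equilibrium measures on complex manifolds, {\it Acta Math.}
{\bf 207} (2011), 1--27.

\bibitem{bo} R.\,P.\,Boas, {\it Entire Functions}, Academic Press, 1954.

\bibitem{blw} L.\,Bos, N.\,Levenberg, S.\,Waldron, Pseudometrics, distances and
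multivariate polynomial inequalities, {\it J. Approx. Theory} {\bf 153} (2008),
80--96.

\bibitem{blmr} D.\,Burns, N.\,Levenberg, S.\,Ma'u, Sz.\,R\'ev\'esz,
Monge--Amp\`ere measures for convex bodies and Bernstein--Markov type
inequalities, {\it Trans. Amer. Math. Soc.} {\bf 362} (2010), 6325--6340.

\bibitem{h} L.\,A.\,Harris, A proof of Markov's theorem for polynomials on Banach
spaces, {\it J. Math. Anal. Appl.} {\bf 368} (2010), 374--381.

\bibitem{it} K.\,G.\,Ivanov, V.\,Totik, Fast decreasing polynomials,
{\it Constr. Approx.} {\bf 6} (1990), 1--20.

\bibitem{knt} S.\,Kalmykov, B.\,Nagy, V.\,Totik, Bernstein- and Markov-type
inequalities for rational functions, {\it Acta Math.} {\bf 219} (2017), 21--63.

\bibitem{k} M.\,Klimek, {\it Pluripotential Theory}, Oxford University Press, 1991.

\bibitem{kl} A.\,Kro\'o, D.\,S.\,Lubinsky, Christoffel functions and universality
in the bulk for multivariate orthogonal polynomials, {\it Canad. J. Math.}
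{\bf 65} (2013), 600--620.

\bibitem{l} D.\,S.\,Lubinsky, A new approach to universality limits involving
orthogonal polynomials, {\it Ann. of Math.} {\bf 170} (2009), 915--939.

\bibitem{ns} G.\,Nikolov, A.\,Shadrin, On Markov--Duffin--Schaeffer inequalities
with a majorant. II, arXiv:1210.7795.

\bibitem{r06} Sz.\,Gy.\,R\'ev\'esz, A comparative analysis of Bernstein type
estimates for the derivative of multivariate polynomials,
{\it Ann. Polon. Math.} {\bf 88} (2006), 229--245.

\bibitem{sa} Y.\,Sarantopoulos, Bounds on the derivatives of polynomials on
Banach spaces, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 110} (1991),
307--312.

\bibitem{si} B.\,Simon, Two extensions of Lubinsky's universality theorem,
{\it J. Anal. Math.} {\bf 105} (2008), 345--362.

\bibitem{sk} V.\,I.\,Skalyga, Bounds for the derivatives of polynomials on
centrally symmetric convex bodies, {\it Izv. Math.} {\bf 69} (2005), 607--621.

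\bibitem{t01} V.\,Totik, Polynomial inverse images and polynomial inequalities,
{\it Acta Math.} {\bf 187} (2001), 139--160.

\bibitem{t09} V.\,Totik, Universality and fine zero spacing on general sets,
{\it Ark. Mat.} {\bf 47} (2009), 361--391.

\bibitem{tz} V.\,Totik, Y.\,Zhou, Sharp constants in asymptotic higher order
Markov inequalities, {\it Acta Math. Hungar.} {\bf 152} (2017), 227--242.

\end{thebibliography}

\end{document}
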